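# Random $K_5$-minor-free graphs converge to the Brownian sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a uniform connected labelled graph with $n$ vertices and no $K_5$ minor, rescaled by a constant times $n^{-1/4}$, converges to the Brownian sphere.

The proof has two main steps. First, cutting the graph along separators of size at most three leaves one giant planar core. The rest of the graph acts only through random lengths, carried by the edges and by some triangles of the core.

Second, the same core is found inside a Boltzmann map made of quadrangles and hexagons. We show that first-passage percolation on this map is asymptotically a multiple of its graph distance.

## 1 Introduction

Le Gall [LG] and Miermont [Mi] proved that large random quadrangulations converge to the Brownian sphere $\mathrm m_\infty$. The same limit has since been found for many families of planar maps. Graphs that come without an embedding are harder to handle. Albenque, Fusy and Lehéricy [AFL], and independently Stufler [S1], obtained $\mathrm m_\infty$ as the limit of random cubic planar graphs. Their idea is to keep only the giant 3-connected component, to encode the rest in random edge lengths, and to show that these lengths multiply large distances by a constant.

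We carry this idea to a class of graphs that cannot be drawn on any fixed surface.

**Theorem 1.** *Let $G_n$ be uniform among the connected graphs on $\{1,\dots,n\}$ with no $K_5$ minor, and let $\mu_n$ be the uniform measure on its vertices. There is a constant $\mathrm c\in(0,\infty)$ such that*
$$\Big(V(G_n),\ \frac{d_{\rm gr}}{\mathrm c\,n^{1/4}},\ \mu_n\Big)\longrightarrow \mathrm m_\infty$$
*in distribution for the Gromov–Hausdorff–Prokhorov (GHP) topology.*

We first recall earlier work. Planar graphs were counted by Giménez and Noy [GN]. Their method extends to $K_{3,3}$-minor-free graphs [GGNW], and to classes whose 3-connected members are understood [GNR]. On the metric side, subcritical classes converge to the Brownian tree [PSW], and random planar graphs have diameter $n^{1/4+o(1)}$ [CFGN]. Stufler [S2] recently obtained the Brownian sphere for non-separable maps.

None of these results applies to $G_n$. By Wagner's theorem [Wa], excluding $K_5$ involves gluings along three vertices. These turn out to occur in linear number inside the giant 3-connected component, which is therefore not a planar map.

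### General strategy of the proof and organization of the paper

**Decomposition along separators of size three.** In Section 3 we cut further and reach a planar *core*, whose edges and marked triangles carry independent decorations. We derive the counting estimates needed to show that one core is giant. Section 5 shows that the decorations are metrically small and induce lengths with exponential tails.

**Modification of distances in a Boltzmann map.** Section 4 builds a random map $\mathfrak M_N$ with the same core, and proves that it converges to $\mathrm m_\infty$. Section 6 puts bounded random lengths on its faces, which define a distance $d^\star$, and proves the following.

**Theorem 2.** *There is a constant $c_\Lambda>0$, depending on the law of the lengths, such that $N^{-1/4}\sup|d^\star-c_\Lambda d|\to0$ in probability, where $d$ is the graph distance on $\mathfrak M_N$.*

Results of this kind go back to Curien and Le Gall [CLG]; see also [Le, AFL]. We borrow their subadditivity across layers and their way of removing the conditioning on the size. Their exactly solvable skeleton is not available here. We obtain the lower bound instead by transplanting a fast crossing into an arbitrary layer.

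**From the map back to the graph.** Section 7 concludes. It truncates the lengths as in [AFL] and projects the masses as in [AW]. To match the random sizes of the two cores, it uses Stufler's argument based on Wiener's theorem [S2].

## 2 Preliminaries

All maps are planar and properly coloured in black and white. Apart from a possible outer face, their faces have degree 4 (*quadrangles*) or 6 (*hexagons*). The *size* $|M|$ of a map is its number of black vertices, and $d$ is its graph distance. As a measured metric space, a map is its set of black vertices with the uniform measure.

Series of labelled graphs are exponential, and unrooted maps are counted with a factor $1/|\mathrm{Aut}|$. Evaluating a series at a point of convergence defines a *Boltzmann law* on the objects it counts.

A series is *of type $3/2$ at $x_c$* if it is analytic in some domain $\{|x|<x_c+\eta\}\setminus[x_c,\infty)$, and near $x_c$ is an analytic function of $X=\sqrt{1-x/x_c}$ with no linear term. Its *singular term* is the term in $X^3$.

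A quantity is *negligible* if it decays faster than every power of the size parameter. The letters $c,C$ denote positive constants that may change from line to line. We use that $\mathrm m_\infty$ is homeomorphic to the sphere [LGP] and that its measure has full support.

## 3 The planar core of $K_5$-minor-free graphs

### 3.1 Decomposition into planar pieces

A *piece* is a 3-connected planar graph with at least four vertices, together with a set of *marked* facial triangles and a set of *real* edges. Every edge that lies on no marked triangle must be real.

A *gluing* is obtained by identifying pieces in a tree-like way along their marked triangles, and keeping only the real edges. Each glued triple must lie in at least three pieces, and pieces sharing an edge must agree on whether it is real. A *branch* at a glued triple is one of these pieces with everything behind it, without the edges inside the triple.

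**Lemma 3.** *Gluings are 3-connected and have no $K_5$ minor. Every 3-connected $K_5$-minor-free graph comes from exactly one gluing, except $K_{3,3}$ (two gluings) and the Wagner graph $V_8$ (none).*

*Proof.* Call *triad* a set of three vertices whose removal leaves at least three components. We use Wagner's theorem in the following form [Wa, KM]: a 3-connected non-planar graph with no $K_5$ minor is $V_8$ or has a triad.

Let $S,S'$ be triads of a 3-connected graph $G$, and suppose that $S'$ meets two components of $G-S$. Every component of $G-S'$ is adjacent to all of $S'$, so it must meet $S$. Hence there are three such components, each containing one vertex of $S$. The same holds with $S$ and $S'$ exchanged. The intersection of a component of $G-S$ with one of $G-S'$ then has at most two neighbours, so it is empty. Thus $G=K_{3,3}$. In every other graph, triads do not cross.

Let $S$ be a triad and $G'$ a component of $G-S$. Adding a triangle on $S$ to $G[G'\cup S]$ gives a 3-connected minor of $G$. The set $S$ does not separate this minor, and its triads are the other triads of $G$ that it contains. So splitting at all triads gives the same graphs in any order. These graphs have no triad and contain a triangle, so they are planar. The added triangles are non-separating, so they are faces.

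Conversely, a gluing is a subgraph of a clique-sum of planar graphs, so it has no $K_5$ minor. By induction, a branch minus its triple is connected and adjacent to all three vertices. After two vertices are deleted, the ends of a surviving non-real edge are still joined through one of three branches. So the gluing is 3-connected. Outside $K_{3,3}$, a triad that is not a glued triple would be a triad of a planar piece, which is impossible. ∎

A *core* is a map of size at least four with no 2-cycle, in which every 4-cycle bounds a face.

**Lemma 4.** *Cores are in bijection with embedded pieces. Black vertices, quadrangles and hexagons correspond to vertices, real edges and marked triangles.*

*Proof.* This extends the correspondence of [MS]. The faces of a core are bounded by cycles, since otherwise its size would be at most three. Draw the black diagonal of each quadrangle and the black triangle of each hexagon.

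Consider a closed curve meeting the resulting plane graph in at most two points, both vertices. It can be deformed, without crossing a black vertex, into a closed walk of length at most four in the core. So one of its sides contains no black vertex. The graph is therefore 3-connected once parallel edges are merged. Two diagonals are never parallel, since a non-facial 4-cycle would surround them.

Conversely, draw the real edges and marked triangles of a piece side by side, as separate objects. Put a white vertex in each remaining face and join it to the corners of that face. By 3-connectivity, two black vertices have at most two common white neighbours. When they have two, these surround a real edge. So the result is a core. ∎

Let $P(v,z,u)$ count labelled pieces by vertices, real edges and marked triangles. By Whitney's theorem, $2P$ counts cores. The series $W(v,z)$ of branches and $U(v,z)$ of sets of at least two branches satisfy
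$$W=\Phi(v,z,U),\qquad U=e^W-1-W,\qquad\text{where }\ \partial_uP=\tfrac16v^3(1+z)^3\,\Phi. \tag{1}$$
A tree has one more node than it has edges. So the series of 3-connected $K_5$-minor-free graphs is
$$T=P(v,z,U)+\tfrac16v^3(1+z)^3\big(e^W-1-W-\tfrac12W^2-WU\big)+\tfrac1{16}v^8z^{12}-\tfrac1{72}v^6z^9. \tag{2}$$

A graph has no $K_5$ minor if and only if its 3-connected components have none. Let $D(v)$, $Y(v)$, $\mathsf C(x)$ and $V=x\mathsf C'$ count networks, blocks, connected graphs and rooted connected graphs in our class. With $\Psi=2v^{-2}\partial_zT$, the standard equations [GN, GNR] are
$$\begin{gathered}\log\frac{1+D}2=\frac{vD^2}{1+vD}+\Psi(v,D),\qquad V=xe^{Y'(V)},\qquad \mathsf C=Y(V)+V+V\log\frac xV,\\ Y=T(v,D)-\frac{vD}2+\frac{\log(1+vD)}2+\frac{v^2}2\Big(D+\frac{D^2}2+(1+D)\log\frac2{1+D}\Big).\end{gathered}\tag{3}$$
Blocks with a marked edge have series $v^2(1+D)/4$.

Equations (2) and (3) write $\mathsf C$ as $P(V,D,U)$ plus an explicit analytic function of $(x,V,D,U,W)$. By (1) and (3), this expression is *stationary* in the last four variables.

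A connected graph with a marked core is obtained by attaching *decorations* to the core:

- a rooted connected graph at each black vertex;
- a network in each quadrangle;
- a set of at least two branches in each hexagon, with edges replaced by networks.

Each new vertex of a network or branch carries a rooted connected graph. The three kinds of decorations have series $V$, $D(V)$ and $U(V,D(V))$. The core vertices to which a decoration is attached are its *terminals*.

### 3.2 Counting cores

Let $M_j$ count maps with an outer face of degree $2j$, rooted at a black outer corner. The weights are $s$ and $t$ per black and white vertex, $1/E$ per edge, and $y$ and $u$ per inner quadrangle and hexagon. As in [FG], define $p,q$ by
$$\begin{aligned}Ep&=s+y(p^2+2pq)+u(p^3+6p^2q+3pq^2),\\ Eq&=t+y(q^2+2pq)+u(q^3+6q^2p+3qp^2).\end{aligned}\tag{4}$$
Put $\xi=(1+pw)(1+qw)/w$ and $Q=E\xi-y\xi^2-u\xi^3$. The part of $Q$ with positive powers of $w$ is $g=c_1w+c_2w^2+c_3w^3$, where
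$$c_1=pq\big[E-2y(p+q)-3u(p^2+3pq+q^2)\big],\quad c_2=-(pq)^2\big[y+3u(p+q)\big],\quad c_3=-u(pq)^3.$$
The part with negative powers is $\tilde g(w)=g(1/(pqw))$.

System (4) says that $g(-1/p)=-t$ and $g(-1/q)=-s$. Evaluating at $\xi=0$ gives $Q=g+\tilde g+s+t$. Hence $(s+g)(t+g)-Qg=st-g\tilde g$ is a polynomial in $\xi$ with no constant term. For a series $\sum_{j\ge1}M_j\xi^{-j}$, this property is Tutte's root-edge recursion, whose first equation is $EM_1=st+yM_2+uM_3$. So $g=\sum_j M_j\xi^{-j}$, which gives
$$M_1=c_1,\quad M_2=c_2+(p+q)M_1,\quad M_3=c_3+2(p+q)M_2-(p^2+pq+q^2)M_1. \tag{5}$$

We use the substitution bijection of [BG2, §3.1], which preserves vertices. A map with outer degree 6 arises in a unique way from one with no 2-cycle, in which every 4-cycle bounds an inner face. One first replaces each quadrangle by a *filling*, a map with no 2-cycle bounded by a 4-cycle. One then replaces each edge by a *fat edge*, a map with outer degree 2. Therefore
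$$M_1=st\,\varepsilon,\qquad M_2=\varepsilon^2\big(st(s+t)+s^2t^2z\big),\qquad M_3=\varepsilon^3I(z,u\varepsilon^3).$$
Here $\varepsilon$ counts fat edges, $z$ counts fillings with face weights $y\varepsilon^2,u\varepsilon^3$, and $I$ counts the reduced maps.

Choose $E$ so that $\varepsilon=1$. Take $s=v$ and $t=1$, and write $p=vA$, $q=B$ with $A=1+a$, $B=1+vb$. Substituting (5) in $g(-1/p)=-t$ and $g(-1/q)=-s$ gives
$$a=z+vb^2+uvA^3B^2,\qquad b=z+a^2+uA^2B^3. \tag{6}$$
The maps in $I$ whose boundary is not a cycle contribute $v(v^2+3v+1)+3zv^2(v+1)$. By (5), the others contribute $v^3J$, where $J=2z(a+b)-ab+uA^2B^2(1-vab)$. Using (6) and the formula for $c_2$, we get
$$J=3z(a+b)-3ab+a^3+vb^3+uA^3B^3,\qquad y=\frac{z+a^2+vb^2}{A^2B^2}-2u(vA+B). \tag{7}$$
By (6), both right-hand sides are stationary in $(a,b)$. Hence
$$\partial_zJ=3(a+b),\quad\partial_uJ=A^3B^3,\quad\partial_zy=(AB)^{-2},\quad\partial_uy=-2(vA+B). \tag{8}$$

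A filling is of one of three kinds. It is a single face, or it is cut by a path of length two between opposite corners. Otherwise it arises by substitution from a map in which all 4-cycles except the boundary bound inner faces. Let $H$ count the maps of this last kind. Then
$$H=z-y-\frac{vz^2}{1+vz}-\frac{z^2}{1+z},\qquad (1+z)^3\Phi=J-3z^2-z^3-u(1+z)^3, \tag{9}$$
where the second identity removes the maps with no inner black vertex. The terms of $H$ of degree at least two in $v$ form $4v^{-2}\partial_zP$.

### 3.3 Singularity analysis

**Proposition 5.** *There is a point $(v_c,z_c,u_c)$ at which system (6) is critical and near which*
$$P=P_0+P_1\Delta^{5/2}. \tag{10}$$
*Here $P_0,P_1,\Delta$ are analytic, $P_1\neq0$, and $\Delta$ vanishes at this point and has negative partial derivatives. The series $V$, $D(V)$, $U(V,D(V))$ and $W(V,D(V))$ are of type $3/2$ at some $x_c$. The first three take the values $v_c,z_c,u_c$ there, and the third has a non-zero singular term.*

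*Proof. Step 1: numerical bounds.* Assume that $1\le z\le1.2$ and $0\le u\le0.012$, and that $a,b$ converge at $(v,z,u)$. The Jacobian of (6) then has spectral radius at most 1, so $4vab\le1$. We claim that
$$vz^2\le\tfrac1{20},\qquad vb\le\tfrac16,\qquad a\le1.6z.$$

- With $a=z\theta$, (6) gives $vz^2\le z^2(a-z)/(z+a^2)^2\le(\theta-1)/(1+\theta^2)^2\le1/20$.
- If $vb>1/6$, then $a>1+(1+a^2)/6$. So $a>3/2$, and $4vab>1$.
- We have $vb^2\le b/(4a)$ and $vA^3\le A^3/(4a(1+a^2))\le1$. So (6) gives $\frac34a\le z+\frac z{4a}+u\big(1.37+1.59\frac{A^2}{4a}\big)$, which fails for $a\ge1.6z$.

It follows that $AB\le1.55(1+z)$. With $\alpha=a-z$, eliminating $b$ from $J$ gives
$$(1+z)^3\Phi=\alpha z(1+z)-z\alpha^2-\alpha^3+u\big[A^2B^2(A-2\alpha B)-(1+z)^3\big].$$
The first three terms add up to at most $z(1+z)^2/4$. Also $A^2(A-2\alpha)\le\frac{32}{27}(1+z)^3$. Together with (8), this yields
$$\Phi\le\frac z{4(1+z)}+0.62u<0.15,\qquad \partial_u\Phi\le1.55^3-1<2.73,$$
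$$\partial_z\Phi\le\frac{3(0.6z+1.56z^2+0.163)}{(1+z)^3}\le1.$$

Put $\bar\Psi=2v^{-2}\partial_z(P+v^8z^{12}/16)$. Every edge of a gluing lies in a piece, so $\Psi(v,z)\le\bar\Psi(v,z,U)$ coefficientwise. By (8) and (9),
$$\partial_zH\le(1+z)^{-2}-(AB)^{-2}\le0.146,\qquad\partial_uH-2=2v(A+b)\le0.626.$$
So $\partial_z\bar\Psi\le0.074$ and $\partial_u\bar\Psi\le0.313$. A piece has at least six edges, so $5\bar\Psi\le z\partial_z\bar\Psi+3u\partial_u\bar\Psi$. Hence $\bar\Psi\le0.021$.

*Step 2: the singularity comes from the cores.* Let $v_c$ be the smaller of the radii of convergence of $D(v)$ and $W(v,D(v))$. These series start from 1 and 0. While $D\le1.2$ and $W\le0.15$, we have $U\le0.012$. Step 1 then gives $W<0.15$ and $\log\frac{1+D}2\le0.071<\log1.1$. By continuity these bounds hold on all of $[0,v_c]$. Let $z_c,u_c$ be the values of $D,U$ at $v_c$.

On the closed disc $|v|\le v_c$, the derivative of $\Phi(v,z,e^W-1-W)$ in $W$ has modulus at most $0.162\times2.73<0.45$. So $|\partial_zU|\le0.3$ and $|\partial_z\Psi|\le0.17$. The derivative in $D$ of $2\exp\big(\frac{vD^2}{1+vD}+\Psi\big)-1$ then has modulus at most $2.2(0.11+0.17)<0.62$.

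Thus the implicit function theorem applies to $(W,D)$ wherever $P$ is analytic. By Pringsheim's theorem, (6) is critical at $(v_c,z_c,u_c)$. The other points of the circle $|v|=v_c$ are regular, because $|D(v)|<z_c$ there.

*Step 3: expansions.* System (6) is positive, non-linear and strongly connected. Near the critical point, $a$ and $b$ are therefore analytic in $(v,z,u,\sqrt\Delta)$, with a non-zero term in $\sqrt\Delta$, for some $\Delta$ as in the statement [Dr, Ch. 2]. Integrating $\partial_u^2P=\frac16v^3(A^3B^3-(1+z)^3)$ twice in $u$ gives (10).

Treat $\sigma=\sqrt\Delta$ as a new variable. It enters the equations for $(W,D)$ only at order $\sigma^3$, so $W$ and $D$ are analytic in $(v,\sigma)$. The equation $\Delta(v,D,U)=\sigma^2$ then makes $\sigma$ an analytic function of $\sqrt{1-v/v_c}$ with a simple zero. So $D$, $W$ and $U$ are of type $3/2$ at $v_c$. By stationarity, so is $Y'$.

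In $W'=\partial_v\Phi+\partial_z\Phi\,D'+\partial_u\Phi\,U'$, all factors have non-negative coefficients, and $\partial_u\Phi$ has a square-root term. So $W$ and $U$ have non-zero singular terms.

*Step 4: blocks.* Comparing numbers of vertices and edges gives $v\partial_v\Psi\le z\partial_z\Psi$. Hence $vD'\le2.2(0.05+1.2\times0.17)/0.38<1.5$. A block other than $K_2$ has at least as many edges as vertices, so
$$vY''\le v\big(1+\tfrac14(D-1)+\tfrac14vD'\big)<0.08.$$
Therefore $V=xe^{Y'(V)}$ has no branch point in $|V|\le v_c$. It reaches $v_c$ at $x_c=v_ce^{-Y'(v_c)}$, and composition gives the statement. ∎

### 3.4 The giant core

Give a core $K$ with $f_4$ quadrangles and $f_6$ hexagons the weight $\mathsf w(K)=v_c^{|K|}z_c^{f_4}u_c^{f_6}/|\mathrm{Aut}\,K|$. Let $\mathsf w_k$ be the corresponding law on cores of size $k$.

The next result is a version of the Airy phenomenon [BFSS]. We will use it for graphs and for maps. Consider a weighted class with series $Z(x)$. Suppose that its objects with a marked core $K$ arise by attaching independent decorations, with total series $v(x)^{|K|}z(x)^{f_4}u(x)^{f_6}$. Assume the following.

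- The series of the decorations are of type $3/2$ at $x_c$, not all with zero singular term, and $(v,z,u)(x_c)=(v_c,z_c,u_c)$.
- Up to the factor 2 for embeddings, $Z$ is $P(v,z,u)$ plus an analytic function of $x$ and of finitely many series of type $3/2$. This expression is stationary in those series.

**Proposition 6.** *There are $\mu>0$ and a $3/2$-stable density $\mathfrak h$ such that the random object of size $n$ is, up to $o(1)$ in total variation, obtained as follows.*

1. *Choose $k$ with probability proportional to $\mathfrak h((k-n/\mu)/n^{2/3})$.*
2. *Choose $K$ with law $\mathsf w_k$.*
3. *Attach independent Boltzmann decorations, conditioned on the total size being $n$.*

*With high probability, the conditioning event has probability at least $1/n$, and all decorations have size at most $n^{0.7}$.*

*Proof.* Apply the transfer and quasi-power theorems [Dr] to (10). We get $[v^k]P(v,z_c,u_c)\,v_c^k\sim\kappa k^{-7/2}$. Under $\mathsf w_k$, the numbers $f_4$ and $f_6$ have variance $O(k)$. Their means are $kz\partial_z\Delta/(v\partial_v\Delta)+O(1)$ and $ku\partial_u\Delta/(v\partial_v\Delta)+O(1)$. With high probability, the mean total size given $K$ is thus $\mu k+O(k^{0.6})$, where
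$$\mu=\frac{x\frac{d}{dx}\Delta(v(x),z(x),u(x))}{v\,\partial_v\Delta}\bigg|_{x=x_c}.$$
For such $K$, the stable local limit theorem shows that the total size equals $n$ with probability $\mu^{-1}n^{-2/3}\big(\mathfrak h((k-n/\mu)/n^{2/3})+o(1)\big)$.

Restrict to $|k-n/\mu|\le Ln^{2/3}$. If one decoration has size more than $n^{0.7}$, the total size of the others is below its mean by about $n^{0.7}$. By Chernoff's bound this has probability $O(e^{-cn^{0.1}})$. So we may assume that all decorations are small. Any other core lies in a decoration, so the marked core is then determined by the object. Summing over $k$, these objects have total weight
$$\Big(\int_{-L}^L\mathfrak h+o(1)\Big)\kappa\mu^{5/2}n^{-7/2}x_c^{-n}.$$

It remains to see that $[x^n]Z\sim\kappa\mu^{5/2}n^{-7/2}x_c^{-n}$. Write the stationary expression as $\mathcal L_0+P_1\Delta^{5/2}$ with $\mathcal L_0$ analytic. By stationarity, the gradient of $\mathcal L_0$ along the solution is $O(X^3)$. Removing the odd powers of $X$ from the arguments of $\mathcal L_0$ thus changes it by $O(X^6)$, and makes it analytic in $x$. So the leading singular term of $Z$ is that of $P_1\Delta^{5/2}$, which gives the estimate. Now let $L\to\infty$. ∎

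By Proposition 5, this applies to $G_n$.

## 4 A Boltzmann map with the same core

### 4.1 Choice of the weights

Take $s=v_c$, $t=1$ and $u=u_c$, with $p=v_cA$ and $q=B$ evaluated at the critical point. Define $y$ by (7) and $E$ by $c_1=st$. Then (4) holds. Step 1 above gives $y\ge2/3.41^2-0.024\times1.32>0.1$, and so $E>0$.

The Jacobian matrix of $(p,q)\mapsto(s,t)$ has diagonal entries $1/(AB)-3upq>0$. Its other entries are $-2p(a+b-z)/(AB)^2$ and $-2q(a+b-z)/(AB)^2$. By (6),
$$a+b-z=A(a+uAB^3)=B(b+uvA^3B).$$
So its determinant is $(AB)^{-2}$ times that of system (6), which vanishes. Thus (4) is critical, and $(p,q)$ is its least solution. By (5), fat edges have total weight 1 and fillings have total weight $z_c$.

Let $\mathsf m$ be the measure on unrooted maps given by these weights. The decorations of a core are now fillings and fat edges. They do not shorten distances between core vertices.

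**Lemma 7.** *Proposition 6 applies to $\mathsf m$, with $x=s$.*

*Proof.* The series $p,q$ have square-root singularities at $s=v_c$. Differentiating $c_1$ and using (4) gives $\partial_sM_1=q$ and $\partial_tM_1=p$. So $M_1$ is of type $3/2$ with a non-zero singular term. The series $M_2$ is a polynomial in $p,q$, and $yM_2\le EM_1$ coefficientwise. So it is of type $3/2$, and the same then holds for the decorations.

Let $\tilde P$ be $2P$ plus the terms of size at most three that make $\partial_u\tilde P=I/3$ and $\partial_z\tilde P=v^2H/2$. These two conditions are compatible by (8). Consider
$$\tilde P(s,z,u\varepsilon^3)+\frac{y\varepsilon^2}2\big(s^2z+s^2+s\big)-\frac{s^2}2\int_0^z\Big(\zeta-\frac{s\zeta^2}{1+s\zeta}-\frac{\zeta^2}{1+\zeta}\Big)d\zeta+s(\log\varepsilon-E\varepsilon).$$
It is stationary in $z$ by (9), and in $\varepsilon$ by Tutte's first equation. Its derivatives in $y$ and $u$ are $M_2/2$ and $M_3/3$. So it is the series of unrooted maps, up to a multiple of $s$. ∎

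### 4.2 Convergence to the Brownian sphere

Consider maps with a marked vertex $o$, the *apex*, and a root edge whose black end $\rho$ is farther from $o$ than its white end. Let $\mathbb P$ be proportional to the weight of the map divided by the weight of $o$. Every black vertex other than $o$ can serve as $\rho$. So for any property $\mathcal E$ of $(M,\rho,o)$,
$$\mathsf m(\mathcal E\text{ holds for some }\rho,o)\le C\,\mathbb P(\mathcal E). \tag{11}$$

The bijection of [BDG] codes such a map by a labelled mobile. Its labelled vertices are the vertices other than $o$, and the labels are the distances to $o$ up to a shift. Under $\mathbb P$, the mobile is a multitype branching process.

Keep only its black vertices, each linked to its last black ancestor. The second equation of (4) alone is subcritical, so the erased clusters have exponential tails. We obtain a critical aperiodic Galton–Watson tree $\mathfrak t$ whose offspring and label displacements have exponential moments. Reflecting the mobile and negating its labels preserves its law. So the mean measure $\beta$ of the displacements is a symmetric probability measure.

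Let $\mathfrak M_N$ have law $\mathbb P$ conditioned on $\mathfrak t$ having $N$ vertices. This event has probability of order $N^{-3/2}$. Count white vertices, quadrangles, hexagons and possible root edges along the depth-first order of $\mathfrak t$. Before conditioning, these counts are sums of i.i.d. variables with exponential moments. So they grow linearly, with errors at most $N^{2/3}$, outside an event of negligible probability.

By (11), the same holds for the total counts under $\mathsf m$. So up to $o(1)$ in total variation, $(\mathfrak M_N,o)$ is a mixture of two laws. One is $\mathsf m$ conditioned on size $N$, with a uniform white apex. The other is $\mathsf m$ conditioned on size $N+1$, with a uniform black apex.

**Proposition 8.** *For some $c_0>0$, the map $\mathfrak M_N$ with distance $d/(c_0N^{1/4})$ converges to $\mathrm m_\infty$ for the GHP topology. The uniform measures on its white vertices, quadrangles and hexagons are asymptotically equal to the uniform measure on its black vertices.*

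*Proof.* We use [ADGM, Thm 1.1]. It assumes a critical offspring law with a third moment, a centred $\beta$ with finite variance, and a tail $o(r^{-4})$ for the largest displacement from a vertex. It gives the uniform convergence of the rescaled contour and label processes to the Brownian excursion and the head $\mathsf Z$ of the Brownian snake. White labels are within $O(\log N)$ of the label of their black ancestor.

We conclude by Le Gall's rerooting argument [LG, §8]. The distance between two vertices is at most the sum of their labels, minus twice the least label between them in the contour, plus 2. So the rescaled distances are tight as functions on $[0,1]^2$. Any limit $\mathsf D$ is at most the Brownian metric $\mathsf D^*$, and $\mathsf D(s_*,\cdot)=\mathsf Z-\min\mathsf Z$, where $s_*$ is the time of the minimum.

Let $S,S'$ be independent uniform times. The apex is asymptotically uniform, so $\mathsf D(S,S')$ has the law of $\mathsf D(s_*,S')$. This is also the law of $\mathsf D^*(S,S')$. Hence $\mathsf D=\mathsf D^*$. The claim on measures follows from the linear growth of the counts. ∎

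We record two consequences. Given $\eta,\epsilon>0$, there is $\delta>0$ such that, for large $N$, both of the following hold with probability at least $1-\epsilon$.

**(B)** Every ball of radius $\eta N^{1/4}$ contains at least $\delta N$ vertices of each colour.

**(S)** No set of diameter at most $\delta N^{1/4}$ separates two vertices that are both at distance at least $\eta N^{1/4}$ from it.

Indeed, the limit measure has full support, and the sphere has no cut point.

### 4.3 Growing the map by layers

Consider a cyclic path with steps $\pm1$. Its heights are called *levels*, and even levels are black. We *process* a down-step starting from a black corner as follows.

- With probability $s/(Ep)$, it is declared *final*.
- Otherwise it is replaced by a path of length 3 or 5 with the same ends, which bounds a new face together with the old step. A given path has probability $y\pi/(Ep)$ or $u\pi/(Ep)$ respectively. Here $\pi$ has a factor $p$ for each of its down-steps from a black corner, and $q$ for each other down-step.

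For a white corner, replace $s$ by $t$ and $Ep$ by $Eq$. By (4), each initial down-step grows into an independent critical two-type branching *tree* of faces. The path obtained when all down-steps are final is the *contour*.

Glue each up-step to the next down-step of the contour, cyclically, that returns to its starting level. This gives a map with an apex at the lowest level. The levels are the distances to the apex, up to a shift. Starting from the path down–up at level 0 and closing the outer 2-gon gives the law $\mathbb P$. This is the slice decomposition of [BG1].

A *frontier* at an even level $\ell$ is a cyclic word in the *letters* down–up and down–down–up–up, each starting at level $\ell$. The corners between letters are its *junctions*.

Start from a frontier at level $\ell$, and let $r>0$ be even. Process only the steps that start above level $\ell-r$, and glue. Since faces have degree at most 6, what remains is a frontier at level $\ell-r$, possibly empty. Each of its letters lies on a single face. The faces built so far form a *strip*. Given the strip, the rest of the map is grown from the new frontier.

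A tree *passes* level $\ell$ if its contour goes below $\ell$. The *leftmost geodesic* from a junction consists of the steps at which the contour, read from that junction, reaches a new minimum.

**Lemma 9.**

1. *A tree passes the level $r$ below its root with probability at most $Cr^{-2}$. Moving the root by one level changes the probability of passing a given level by a bounded factor. A frontier grown from one step has expected length at most $C$.*
2. *Let $\mathcal E$ depend only on the strip between levels $0$ and $\ell$. The probability that $\mathfrak M_N$ satisfies $\mathcal E$ and has more than $\eta N$ black vertices of level at most $\ell$ is at most $C\eta^{-1}N^{1/2}\,\mathbb P(\mathcal E)$.*
3. *Follow a leftmost geodesic for $r$ steps, or until the apex. Let $\Gamma$ count the corners of faces and letters at its inner vertices, on the side of the contour. Then $\mathbb Ee^{c\Gamma}\le C^r$, uniformly in the frontier. Moreover $\mathbb P(|M|\le m,\ \deg o\ge j)\le Cme^{-cj}$.*

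*Proof.* (1) Let $\phi(r)$ be the probability that $\mathfrak t$ has a label at most $-r$. With positive probability the root has exactly two children, both with displacement zero. So for $r\ge1$,
$$\phi(r)\le\sum_j\beta(j)\phi(r+j)-c\,\phi(r)^2.$$
The function $f(r)=L/\max(r,1)^2$ satisfies $\sum_j\beta(j)f(r+j)-f(r)\le CLr^{-4}$, by the symmetry of $\beta$. At a positive maximum of $\phi-f$ we would get $cL^2r^{-4}\le CLr^{-4}$. Hence $\phi\le f$ when $L$ is large.

With positive probability, a step produces one down-step starting one level lower, or one level higher, while the other new down-step is final. This gives the second claim, and extends the first to white roots.

For the third claim, weight each unprocessed step by the Perron eigenvector of the mean matrix. The total weight is a non-negative martingale.

(2) Given the strip, the remaining size is a mixture of total sizes of $j$ copies of $\mathfrak t$. Such a total equals $k$ with probability $\frac jk\mathbb P(S_k=-j)$, where $S$ is a centred walk with exponential moments. The non-uniform local limit theorem [Pe] bounds this by $C/k$. Take $k\ge\eta N-1$, and divide by the probability of size $N$.

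(3) Always process the first unprocessed step after the junction. Call it *low* if it starts at most one level above the current minimum of the contour. With conditional probability at least $c$, a low step lowers the minimum within three processings. So the number of low steps spent at each value of the minimum has a geometric tail, conditionally on the past.

The visits of the contour to level $\ell$ while its minimum is $\ell$ are separated by excursions whose first and last steps are glued. These visits therefore form one vertex of the geodesic. The corners found there turn around this vertex, from the incoming edge to the outgoing edge. Consecutive corners are separated by low steps, processed while the minimum was $\ell+1$ or $\ell$. This bounds $\Gamma$.

Finally, every edge at the apex is a low step processed during the last two values of the minimum. There are at most $2m+1$ values in all. ∎

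## 5 First metric estimates

**Lemma 10.** *Among cores of size at most $m$, those with a vertex of degree at least $j$ have $\mathsf w$-weight at most $Cm^Ce^{-cj}$. Those of diameter at least $m^{0.34}$ have negligible weight.*

*Proof.* By [ADJ], it is negligibly likely that $\mathfrak t$ has at most $m$ vertices and height above $m^{0.6}$. The mean measure of the labels in generation $i$ is $\beta^{*i}$. So outside a negligible event, all labels in the first $m^{0.6}$ generations are $O(m^{1/3})$. With Lemma 9(3) and (11), this gives the degree bound for $\mathsf m$, and a diameter bound $O(m^{1/3})$.

A core of size at most $m$ has $O(m)$ faces. With Boltzmann fillings and fat edges, it has size at most $Cm$ with probability at least $1/2$. This operation does not decrease its degrees or its diameter. Two cores of one map share at most two black vertices, so each map arises from $O(m^3)$ cores. ∎

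**Proposition 11.** *For the Boltzmann decorations of $G_n$, the distances between terminals have exponential tails. It is negligibly likely that a decoration has size at most $n^{0.7}$ and a vertex at distance at least $n^{0.24}$ from its terminals.*

*Proof.* The size of the root core of a Boltzmann branch has a polynomial tail. Lemma 10 with $m=e^{c'j}$, for $c'$ small, shows that its maximal degree has an exponential tail.

To join two terminals of the branch, consider the face of the root piece across the side between them. If this face is marked, use one of its branches. Otherwise follow its boundary, and replace each non-real edge by a route through a branch of a marked triangle containing that edge. Distinct edges use distinct triangles, by 3-connectivity.

This recursion is a Galton–Watson process whose offspring has an exponential tail. Its mean is at most $(U/W)\,\partial_u\Phi<0.45$. So the length of the route has an exponential tail.

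The same holds for a route between the poles of an edge-rooted 3-connected component. Indeed, since $\Psi\le\bar\Psi$, its law is dominated by a multiple of the law of a root piece with independent branches, apart from the bounded case $V_8$.

The decomposition of a Boltzmann network into series, parallel and 3-connected parts is a multitype branching process. It is subcritical, since $D'(v_c)<\infty$. Keep one part of each parallel composition, all parts of each series composition, and the networks along the above route in each 3-connected part. The offspring now have exponential tails, hence so does the total progeny. This bounds the distance between the poles, and proves the first claim.

A decoration is built from three nested subcritical branching processes, for blocks, networks and branches. The law of a rooted block is dominated by a multiple of that of a network, by choosing an edge at the root. The expected number of nodes is finite. So outside a negligible event, in a decoration of size at most $n^{0.7}$:

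- each of these processes has height at most $\log^2n$;
- all distances between terminals, and all degrees in cores, are at most $\log^2n$;
- all cores have diameter at most $n^{0.238}$.

From any vertex we reach a terminal by crossing its $O(\log^6n)$ ancestors. Each crossing costs $O(n^{0.238}\log^4n)$. ∎

## 6 Modification of distances

Give each face one random length for each pair of its black corners. These lengths lie in $[1,\Lambda]$. They are independent between faces, with a symmetric law that depends only on the degree. Such a pair of corners is a *face link*.

We also put a *short link* of length 1 between the two black vertices of every 4-cycle whose vertex set is not that of a quadrangle. Its purpose will appear in Section 7. Let $d^\star$ be the resulting distance on black vertices. Note that $d\le2d^\star$.

### 6.1 The time constant and the upper bound

In the strip of height $r$ grown from a frontier $\omega$, the *allowed* links are:

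- the links of its faces;
- the short links whose 4-cycle avoids both frontiers;
- a link of length $\Lambda$ between any two black corners of a letter of $\omega$.

Let $\tau(\omega,x,r)$ be the least length of an allowed path from the junction $x$ to a junction of the lower frontier. If that frontier is empty, the target is instead a black vertex within distance 1 of the apex.

A letter of an intermediate frontier lies on a face, and a vertex off the frontiers has all its faces in the strip. So an allowed path gives an allowed path of no greater length in any larger strip, and a $d^\star$-path in the whole map.

Turning around the white vertices of a leftmost geodesic gives an allowed path of length $O(\Lambda\Gamma)$. By Lemma 9(3), $\mathbb Ee^{c\tau}\le C^r$. Define
$$\mathcal T(r)=\limsup_{L\to\infty}\ \max_{|\omega|=L,\ x}\mathbb E\,\tau(\omega,x,r).$$
As $L\to\infty$, the length of the lower frontier tends to infinity in probability, uniformly in $\omega$. The endpoint of an optimal path depends only on the strip. Hence $\mathcal T(r+r')\le\mathcal T(r)+\mathcal T(r')$, and
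$$c_\Lambda:=\lim_r\mathcal T(r)/r=\inf_r\mathcal T(r)/r\in[\tfrac12,\infty). \tag{12}$$

**Lemma 12.** *For every $\epsilon>0$, we have $\mathbb P\big(\tau(\omega,x,r)>(c_\Lambda+\epsilon)r\big)\le Ce^{-cr}$, uniformly in $\omega$ and $x$.*

*Proof.* Fix $r_0$ and $L_0$ such that $\mathbb E\tau(\omega,x,r_0)\le(c_\Lambda+\epsilon/2)r_0$ whenever $|\omega|\ge L_0$. Cross successive strips of height $r_0$ optimally. The costs have uniformly bounded conditional exponential moments. So their sum exceeds the sum of their conditional means by $\epsilon r/4$ only with exponentially small probability.

A non-empty frontier shorter than $L_0$ is the last non-empty one with probability at least $c$. So the number of such frontiers has an exponential tail. ∎

Apply this from the root of the map, for every even $r\ge N^{1/5}$, and use (11). With high probability, all pairs of black vertices of $\mathfrak M_N$ satisfy
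$$d^\star\le(c_\Lambda+\epsilon)\,(d+N^{1/5}+2). \tag{13}$$

### 6.2 The lower bound and proof of Theorem 2

Write $\lambda=N^{1/4}$ and $h=d(\rho,o)$. Let $o'$ be a black vertex within distance 1 of $o$.

Suppose that Theorem 2 fails. By (13), along a subsequence and with probability bounded below, some pair has $c_\Lambda d-d^\star\ge2\epsilon\lambda$. Given the map and $o$, the law of $\rho$ dominates a multiple of the uniform law on the other black vertices. By (B), the pair $(\rho,o)$ falls near the bad pair with probability bounded below. Using (13) again,
$$d^\star(\rho,o')\le c_\Lambda h-\epsilon\lambda$$
*with positive probability*. Below, this phrase means with probability bounded below along the subsequence.

We will contradict (12). Small constants $\eta,\delta,\zeta,\theta$ are chosen in this order, and levels are rounded to even integers.

*Step 1: a fast strip.* Discarding events of small probability, we may assume the following.

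- We have $h\le C_0\lambda$.
- All degrees are at most $\log^2N$, by Lemma 9(3) and (11).
- The ball of radius $\eta\lambda/2$ around $o$ has size at least $cN$, by (B). So Lemma 9(2) applies at all levels above $-h+\eta\lambda$.
- Every frontier with level in $[-h+\eta\lambda,-\eta\lambda]$ has diameter at least $\delta_0\lambda$, by (S).

Cut this range of levels into strips of height $r=\delta\lambda$, and take a $d^\star$-geodesic from $\rho$ to $o'$. For each strip, stop the geodesic when it first comes within distance 2 of the lower frontier. Keep the portion after its last visit within distance 2 of the upper frontier.

These portions are disjoint. For small $\eta$ and $\delta$, one of them has length at most $(c_\Lambda-\epsilon_1)r$, where $\epsilon_1=\epsilon/(3C_0)$. The number of strips is bounded. So for some deterministic $\ell_0$, this holds with positive probability for the strip from $\ell_0$ to $\ell_4=\ell_0-r$.

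For any level $\ell\in[\ell_0-\zeta r,\ell_0]$, the end of this portion is an allowed path in the strip from $\ell$ to $\ell_4$. Turning around white vertices extends it to junctions of both frontiers, at an extra cost $O(\log^2N)$.

*Step 2: choice of levels.* Put $\ell_3=\ell_0-2\zeta r$. Let $n(\ell)$ count the trees rooted on the frontier at level $\ell$ that pass $\ell_3$. This number does not decrease as $\ell$ decreases. By Lemma 9(1) and (2), $n(\ell_0-\zeta r)$ is tight on our event.

So for small $\theta$, there are deterministic levels $\ell_1$ and $\ell_2=\ell_1-\theta r$ in $[\ell_0-\zeta r,\ell_0]$ such that, with positive probability, we also have $n(\ell_1)=n(\ell_2)$.

Call *tall* the trees rooted on frontier $\ell_1$ that pass $\ell_2$. Their number $m$ is tight for the same reason. They divide frontier $\ell_2$ into arcs, separated by junctions $x_1,\dots,x_m$. Each arc carries at most one tree that passes $\ell_3$.

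Hence every junction $x$ of frontier $\ell_2$ is *close* to some $x_j$, meaning that the contour between them stays at or above $\ell_3$. The leftmost geodesics from $x$ and $x_j$ then reach the same vertex at level $\ell_3$.

*Step 3: opening the strip.* By Step 1, there is an allowed path $\gamma$ of length at most $(c_\Lambda-\epsilon_1/2)r$ from a junction of frontier $\ell_2$ to one of frontier $\ell_4$. If $\gamma$ came within distance 2 of the leftmost geodesic from every $x_j$, frontier $\ell_2$ would have diameter $O(r)$. This is impossible when $\delta$ is small compared with $\delta_0$.

Cut the strip along one of these geodesics that $\gamma$ avoids. The open strip depends only on the linear list of tall trees, read from the cut. Call a list with a marked gap *good* if the following hold.

- Its open strip has at most $N$ letters on top.
- The open strip contains an allowed path of length at most $(c_\Lambda-\epsilon_1/2)r$, at distance more than 2 from both sides.
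- This path goes from a junction close to the marked gap to a junction at the bottom.

With positive probability, the tall trees of $\mathfrak M_N$ are bounded in number and form a good list, for some cut and some gap.

*Step 4: removing the conditioning.* This event depends only on the strip above $\ell_4$. By Lemma 9(2), its probability under $\mathbb P$ is at least $cN^{-1/2}$. By Lemma 9(1), frontier $\ell_1$ is non-empty with probability at most $CN^{-1/2}$.

Given that frontier and the positions of the tall trees, these trees are independent. So we can fix a bounded $m$, a gap and root levels in $\{\ell_1,\ell_1-1\}$ with the following property. Independent trees with these root levels, conditioned to pass $\ell_2$, form a good list with positive probability.

*Step 5: transplanting the list.* Let $\omega$ be any sufficiently long frontier at level $\ell_1+2$, and let $x_0$ be a junction. Among the trees of $\omega$ that pass $\ell_2$, take $m$ consecutive ones, so that $x_0$ lies in the marked gap. Given their positions, they are independent.

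Any one of these trees may begin with a fixed finite pattern in which all down-steps are final, except one at the prescribed root level. By Lemma 9(1), this has probability at least $c$ given that the tree passes $\ell_2$. The remaining subtree then has the law used in Step 4. So the $m$ subtrees form a good list with positive probability, uniformly in $\omega$. In that case the fast path is still allowed, because it stays away from the sides.

The leftmost geodesic from $x_0$ reaches level $\ell_2$ at the marked gap. Continue it to level $\ell_3$, and climb back along the leftmost geodesic from the start of the fast path. By Lemma 9(3) and a union bound over $2N+1$ junctions, this costs at most $C\zeta r$ with probability $1-o(1)$. Here $C$ does not depend on $\zeta$.

Put $r'=\ell_1+2-\ell_4\ge(1-\zeta)r$. For small $\zeta$, we have shown that
$$\tau(\omega,x_0,r')\le(c_\Lambda-\epsilon_1/4)\,r'$$
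with positive probability, uniformly over long $\omega$. By Lemma 12 and the exponential moment bound, $\mathbb E(\tau-c_\Lambda r')_+=o(r')$. Hence $\mathcal T(r')<c_\Lambda r'$ for large $N$. This contradicts (12) and proves Theorem 2. ∎

## 7 From the Boltzmann map to the random graph

### 7.1 The core with the distances induced by the graph

Let $\nu_4$ be the law of the distance between the poles of a Boltzmann network. Let $\nu_6$ be the joint law of the three distances between the terminals of a hexagon decoration. Their least values, $1$ and $(2,2,2)$, have positive probability.

On a core $K$, independent face lengths with these laws define a distance $d_K^\star$. It is the distance induced by the graph when the decorations are independent. Let $\bar d$ be its expectation given $K$. Let $\bar d_\Lambda$ be the same for lengths truncated at $\Lambda\ge3$.

**Lemma 13.**

1. *We have $\bar d_\Lambda\le\bar d\le(1+\eta_\Lambda)\bar d_\Lambda$, where $\eta_\Lambda\to0$ does not depend on $K$.*
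2. *Let $K$ have size at most $n$, diameter at most $n^{0.34}$ and degrees at most $\log^2n$. Then $\mathbb P(\sup|d_K^\star-\bar d|>n^{1/5})$ is negligible. The same holds for truncated lengths.*

*Proof.* (1) Fix two vertices. For a face $f$, let $\mathcal A_f$ be the event that, when the lengths of $f$ are set to their least value, every truncated geodesic uses $f$. This event is independent of the lengths of $f$. A path uses at most as many faces as its length, so $\sum_f\mathbb P(\mathcal A_f)\le C\bar d_\Lambda$.

If a truncated geodesic uses a link of $f$ longer than $\Lambda$, then $\mathcal A_f$ holds. Let $\Sigma_f$ be the sum of the lengths of $f$. Then
$$\bar d-\bar d_\Lambda\le\sum_f\mathbb P(\mathcal A_f)\,\mathbb E[\Sigma_f;\ \Sigma_f>\Lambda],$$
and Proposition 11 concludes.

(2) By Proposition 11, we may truncate the lengths at $L=\log^2n$. A bound $d_K^\star\le j$ for a given pair is certified by at most $j$ faces. Talagrand's convex distance inequality [Ta] thus gives
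$$\mathbb P(d_K^\star\le j)\,\mathbb P(d_K^\star\ge j+i)\le\exp\big(-i^2/(16L^2j)\big).$$
Here $j\le n^{0.34}\log^4n$, so the fluctuations are $o(n^{1/5})$ outside a negligible event. ∎

**Proposition 14.** *Let $K$ be the giant core of $\mathfrak M_N$. There is $c_*\in(0,\infty)$ such that $N^{-1/4}\sup|\bar d-c_*d|\to0$ in probability.*

*Proof.* A network lacks the edge between its poles with probability $(z_c-1)/(2z_c)$. This is less than $y/z_c$, since $z_c\le1.2$ and $y>0.1$. So there is a probability law $\nu_4'$ with
$$\nu_4=\frac y{z_c}\,\nu_4'+\Big(1-\frac y{z_c}\Big)\delta_1.$$
Give the faces of $\mathfrak M_N$ lengths with laws $\nu_4'$ and $\nu_6$, truncated at $\Lambda$.

A $d^\star$-path can leave a decoration only through its black boundary vertices. In particular, fat edges are dead ends. The filling of a quadrangle of $K$ is a single face with probability $y/z_c$. Otherwise its boundary is not the boundary of a face, so it carries a short link, and no route is shorter. There is no other short link between core vertices.

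So before conditioning on the size, the restriction of $d^\star$ to $K$ has exactly the law of the truncated $d_K^\star$. By Proposition 6 and Lemmas 10 and 13(2), it stays within $O(N^{1/5})$ of $\bar d_\Lambda$ after conditioning. Theorem 2 gives $\sup|\bar d_\Lambda-c_\Lambda d|=o(N^{1/4})$ in probability. By Lemma 13(1), $c_\Lambda$ increases to a finite limit $c_*$, and the claim follows. ∎

### 7.2 Projection of the masses

**Lemma 15.** *After rescaling by $N^{-1/4}$, the GHP distance between $\mathfrak M_N$ and its giant core $K$ tends to 0 in probability. The uniform measures on the black vertices, quadrangles and hexagons of $K$ are asymptotically equal.*

*Proof.* The decorations have size $O(N^{0.7})$. By (B), every vertex is within distance $o(N^{1/4})$ of $K$.

Let $\mathbf m$ be the vector of the three counting measures on $K$, divided by $N$. Let $\mathbf m'$ be the same vector for $\mathfrak M_N$. Let $\mathbf A$ be the matrix of logarithmic derivatives of the core weights $(v,z,u\varepsilon^3)$ with respect to the map weights $(s,y,u)$. Its entries are the mean numbers of black vertices, quadrangles and hexagons contributed by each element of $K$. Here each face is credited with half of each adjacent fat edge.

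With high probability, no decoration has more than $N^{0.8}$ faces. Indeed, the laws of the decorations are dominated by multiples of $\mathbb P$, under which the number of faces per vertex of $\mathfrak t$ has an exponential tail.

Partition $K$ into a tight number of cells of small rescaled diameter. In each cell, apply Bernstein's inequality to the counts truncated at $N^{0.8}$. A deviation $\epsilon N$ has negligible probability, so it remains unlikely after conditioning. Thus $\mathbf m'=\mathbf A\mathbf m+o(1)$ in the bounded-Lipschitz norm.

The matrix $\mathbf A$ is invertible. Indeed, (7) and Tutte's first equation recover the map weights from the core weights. By the stationarity in (7), these formulas have finite first derivatives at the critical point.

By Proposition 8, each component of $\mathbf m'$ is asymptotically a multiple of the uniform measure. So the same holds for $\mathbf m$. ∎

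### 7.3 Proof of Theorem 1

Let $\mu_G$ and $\mu_M$ be the constants of Proposition 6 for graphs and for maps. Rescale a core of size $k$ by $1/(c_0(\mu_Mk)^{1/4})$. Let $f(k)$ be either of the following quantities.

- The difference $\mathsf w_k(\varphi)-\mathbb E\varphi(\mathrm m_\infty)$, for a bounded Lipschitz function $\varphi$ on the GHP space.
- The $\mathsf w_k$-probability that $\sup|\bar d-c_*d|>\epsilon k^{1/4}$, or that two of the measures in Lemma 15 differ by more than $\epsilon$.

Put $f_n(x)=f(\lfloor n/\mu_G+xn^{2/3}\rfloor)$. For $\theta\in\mathbb R$, apply Propositions 6, 8 and 14 and Lemma 15 with $N=\lfloor\mu_M(n/\mu_G+\theta n^{2/3})\rfloor$. We obtain
$$\int f_n(x)\,\mathfrak h_M(x-\theta)\,dx\longrightarrow0,$$
where $\mathfrak h_M$ is a fixed stable density.

We now follow [S2]. The Fourier transform of $\mathfrak h_M$ has no zero, so by Wiener's theorem its translates span a dense subspace of $L^1(\mathbb R)$. The functions $f_n$ are uniformly bounded. Hence $\int f_n\mathfrak h\to0$ for every integrable $\mathfrak h$.

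Take for $\mathfrak h$ the density that Proposition 6 gives for $G_n$. Then the rescaled giant core $K$ of $G_n$ converges to $\mathrm m_\infty$. It satisfies $\sup|\bar d-c_*d|=o(n^{1/4})$ in probability, and its three uniform measures are asymptotically equal.

The decorations of $G_n$ are independent variables conditioned on an event of probability at least $1/n$. So negligible events remain negligible, and the following hold with high probability.

- By Lemmas 10 and 13(2), the graph distance of $G_n$ restricted to $K$ equals $c_*d+o(n^{1/4})$.
- By Proposition 11, every vertex of $G_n$ is within distance $n^{0.24}$ of $K$.
- By Bernstein's inequality, as in Lemma 15, the projection of $\mu_n$ on $K$ is asymptotically a convex combination of the three uniform measures. So it is close to the uniform measure on the black vertices.

The GHP distance between $(G_n,n^{-1/4}d_{\rm gr})$ and $(K,n^{-1/4}c_*d)$ therefore tends to 0 in probability. This proves Theorem 1, with $\mathrm c=c_*c_0(\mu_M/\mu_G)^{1/4}$. ∎

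## References

[ADGM] L. Addario-Berry, S. Donderwinkel, C. Goldschmidt, R. Mitchell, Discrete snakes with globally centered displacements, arXiv:2505.21823.

[ADJ] L. Addario-Berry, L. Devroye, S. Janson, Sub-Gaussian tail bounds for the width and height of conditioned Galton–Watson trees, *Ann. Probab.* (2013).

[AW] L. Addario-Berry, Y. Wen, Joint convergence of random quadrangulations and their cores, *Ann. Inst. H. Poincaré Probab. Stat.* (2017).

[AFL] M. Albenque, É. Fusy, T. Lehéricy, Random cubic planar graphs converge to the Brownian sphere, arXiv:2203.17245.

[BFSS] C. Banderier, P. Flajolet, G. Schaeffer, M. Soria, Random maps, coalescing saddles, singularity analysis, and Airy phenomena, *Random Structures Algorithms* (2001).

[BDG] J. Bouttier, P. Di Francesco, E. Guitter, Planar maps as labeled mobiles, *Electron. J. Combin.* (2004).

[BG1] J. Bouttier, E. Guitter, Planar maps and continued fractions, *Comm. Math. Phys.* (2012).

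[BG2] J. Bouttier, E. Guitter, On irreducible maps and slices, arXiv:1303.3728.

[CFGN] G. Chapuy, É. Fusy, O. Giménez, M. Noy, On the diameter of random planar graphs, *Combin. Probab. Comput.* (2015).

[CLG] N. Curien, J.-F. Le Gall, First-passage percolation and local modifications of distances in random triangulations, arXiv:1511.04264.

[Dr] M. Drmota, *Random Trees*, Springer, 2009.

[FG] É. Fusy, E. Guitter, The two-point function of bicolored planar maps, *Ann. Inst. H. Poincaré D* (2015).

[GGNW] S. Gerke, O. Giménez, M. Noy, A. Weißl, The number of graphs not containing $K_{3,3}$ as a minor, *Electron. J. Combin.* (2008).

[GN] O. Giménez, M. Noy, Asymptotic enumeration and limit laws of planar graphs, *J. Amer. Math. Soc.* (2009).

[GNR] O. Giménez, M. Noy, J. Rué, Graph classes with given 3-connected components: asymptotic enumeration and random graphs, *Random Structures Algorithms* (2013).

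[KM] A. Kézdy, P. McGuinness, Sequential and parallel algorithms to find a $K_5$ minor, *Proc. SODA* (1992).

[LG] J.-F. Le Gall, Uniqueness and universality of the Brownian map, *Ann. Probab.* (2013).

[LGP] J.-F. Le Gall, F. Paulin, Scaling limits of bipartite planar maps are homeomorphic to the 2-sphere, *Geom. Funct. Anal.* (2008).

[Le] T. Lehéricy, First-passage percolation in random planar maps and Tutte's bijection, arXiv:1906.10079.

[Mi] G. Miermont, The Brownian map is the scaling limit of uniform random plane quadrangulations, *Acta Math.* (2013).

[MS] R. Mullin, P. Schellenberg, The enumeration of c-nets via quadrangulations, *J. Combin. Theory* (1968).

[PSW] K. Panagiotou, B. Stufler, K. Weller, Scaling limits of random graphs from subcritical classes, *Ann. Probab.* (2016).

[Pe] V. Petrov, *Sums of Independent Random Variables*, Springer, 1975, Ch. VII.

[S1] B. Stufler, The scaling limit of random cubic planar graphs, preprint (2022).

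[S2] B. Stufler, Non-bijective scaling limits and phase transitions of planar maps, arXiv:2608.21063.

[Ta] M. Talagrand, Concentration of measure and isoperimetric inequalities in product spaces, *Publ. Math. IHÉS* (1995).

[Wa] K. Wagner, Über eine Eigenschaft der ebenen Komplexe, *Math. Ann.* (1937).
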